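\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Gm{{\mathbb G}_m}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\Ott{{\mathbf O}}
\def\ev{{\rm ev}}
\def\ch{{\rm ch}}

\begin{document}

\title{Varieties with several projective bundle structures in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, over an algebraically closed field of any characteristic, the smooth projective varieties of Picard number $n$ with $n$ independent projective bundle structures. No uniformity is assumed, and the relative dimensions are arbitrary. Every such variety is a product of a rational homogeneous variety and of copies of Ottaviani's sevenfold. We deduce a classification of $\Gm$-actions of bandwidth one in Picard number one, valid in all characteristics.
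\end{abstract}

\maketitle

\section{Introduction}

A variety that is a projective bundle in several ways is expected to be close to homogeneous. For $\P^1$-bundles this is well understood: a complex projective manifold with as many independent $\P^1$-bundle structures as its Picard number is a complete flag manifold \cite{OSWW,OSW}. Grojnowski and Shepherd-Barron extended this to arbitrary base schemes \cite{GS}.

For fibers of higher dimension, Occhetta, Romano and Sol\'a Conde proved that a complex projective manifold of Picard number two with two \emph{mutually uniform} projective bundle structures is rational homogeneous \cite[Theorem 3.2]{ORS}. Some assumption is needed for this conclusion, because of the sevenfold $\Ott$ obtained by projectivizing the Ottaviani bundle on the quadric $Q^5$ (see \cite{Ott,Kan}). Kanemitsu showed that $\Ott$ accounts for all the exceptions in a related class of Fano manifolds, when the Picard number is at least the dimension minus five \cite{Kan}. Recently Rampazzo and Zhang classified complex \emph{roofs} \cite{RZ}; this is the case of Picard number two in which the two bundles have the same rank and a common tautological line bundle.

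These arguments depend on the ground field. The proof in \cite{ORS} uses the classification of uniform bundles of small rank on projective spaces, which Frobenius pullbacks alter. The one in \cite{RZ} relies on \cite{ORS}, and on characterizations of complex projective spaces and quadrics.

Our main result (Theorem \ref{thm:main}) removes from the theorem of \cite{ORS} the restriction on the characteristic, together with the uniformity and the restriction on the Picard number. \emph{Over any algebraically closed field, a smooth projective variety of Picard number $n$ with $n$ independent projective bundle structures is isomorphic to $G/P\times\Ott^s$, with $P$ a reduced parabolic subgroup.} In particular it is a Fano variety and it lifts to characteristic zero. No new examples appear, even in characteristics $2$ and $3$.

From \cite{ORS} we borrow the strategy of lifting the structures to flag bundles, possibly isotropic ones. Our study of a pair of structures starts from several ideas of \cite{RZ}, which are credited where they occur. Two further ingredients take the place of the characteristic zero results. One is an inequality for second Chern classes, which isolates $\Ott$. The other is a doubling construction, which turns a pair of relative dimensions $(1,r)$ into one of relative dimensions $(r+1,r+1)$.

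Finally, Theorem \ref{thm:drum} classifies the varieties of Picard number one with a $\Gm$-action of bandwidth one, and shows that those with nef tangent bundle are homogeneous. Over $\C$ the last assertion is the application given in \cite[Section 5]{ORS}, and it is also covered by the recent preprint \cite{JL} on the Campana--Peternell conjecture, which we do not use.

\medskip
\noindent{\bf Outline:} Section \ref{sec:prelim} collects facts on projective bundles and chains of fibers, and gives a short proof of the case of $\P^1$-bundles. In Section \ref{sec:setup} we state the Main Theorem and a proposition on pairs of structures. Both are proved in Section \ref{sec:proof}. Section \ref{sec:appl} contains the application.

\section{Preliminaries}\label{sec:prelim}

We work over an algebraically closed field $\Bbbk$ of arbitrary characteristic. The bundle $\P(E)$ parametrizes rank one quotients of $E$. We write $H^*$ for \'etale cohomology with coefficients in $\Q_\lambda$, $\lambda\ne{\rm char}\,\Bbbk$, extended to $\C$ by a fixed embedding; Tate twists are omitted.

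\subsection{Rational homogeneous varieties and the Ottaviani sevenfold}
A \emph{rational homogeneous variety} is a quotient $G/P$ of a semisimple group by a reduced parabolic subgroup. As in \cite{ORS}, it is denoted by its Dynkin diagram followed by the marked nodes.

\begin{example}\label{ex:ott}
The variety ${\rm B}_3(1,3)$ of pointed planes in $Q^5$ is a $\P^2$-bundle over ${\rm B}_3(3)\simeq Q^6$. It is also a $\P^3$-bundle over $Q^5$, whose fibers embed linearly in $Q^6$. Let $\Ott$ be the inverse image of a smooth hyperplane section of $Q^6$. This section contains no $\P^3$, so $\Ott$ has two $\P^2$-bundle structures over five-dimensional quadrics.

The choice of the section is irrelevant, since ${\rm Spin}_7$ permutes these sections transitively. Indeed, let $\beta$ be the polarization of the quadratic form $\mathsf q$ on the spin module, and let $e$ be a highest weight vector. A smooth section is cut by $\beta(v,\cdot)$ with $\mathsf q(v)=1$. The group is transitive on nonzero isotropic vectors, so we may assume that $\beta(v,e)=1$. Then $v-e$ is an isotropic vector with $\beta(v-e,e)=1$. Such vectors form the big cell of $Q^6$, on which the stabilizer of $e$ is transitive.
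\end{example}

\subsection{Generalities on projective bundles}\label{ssec:bundles}
A \emph{projective bundle structure} on $Y$ is a smooth morphism $p:Y\to X$ of smooth projective varieties whose fibers are isomorphic to $\P^{a-1}$, $a\ge2$. It need not be Zariski locally trivial. We denote by $T_p,\Omega_p,K_p$ its relative tangent, cotangent and canonical bundles. \'Etale locally $Y=\P(E)$, and the bundles $p^*E(-1)$ glue to an extension
$$0\to\Omega_p\to\cE_p\to\cO_Y\to0 .$$
We have $Y\times_XY=\P(\cE_p)$, and the quotient $\cO_Y$ gives the diagonal. If $y$ is a rational divisor class of degree one on the fibers, there are formal roots $\xi_1,\dots,\xi_a$, whose symmetric functions lie in $H^*(X)$, such that
\begin{equation}\label{eq:roots}
H^*(Y)=H^*(X)[y]\big/\textstyle\prod_i(y-\xi_i),\qquad \ch(T_p)=\sum_ie^{y-\xi_i}-1 .
\end{equation}

Lines in the fibers are called \emph{$p$-lines}. The bundle $T_Y$ is nef on them. They are parametrized by a relative Grassmannian $\cM_p$, with universal family $\pi:\cU_p=\P(\Omega_p)\to\cM_p$. The tautological line bundle of $\P(\Omega_p)$ is $K_\pi$.

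For a smooth projective variety $V$ of dimension $d$ with $c_d(V)\neq0$, and a divisor class $D$, set $\langle D\rangle:=D\cdot c_{d-1}(V)/c_d(V)$. The next formulas are \cite[(2.3)]{RZ}.

\begin{lemma}\label{lem:mean}
If $X$ has nonzero Euler characteristic, then $\langle p^*D\rangle=\langle D\rangle$ and $\langle -K_p\rangle=\binom a2$.
\end{lemma}

\begin{proof}
With $d=\dim X$ we have $c_{d+a-2}(Y)=c_{a-1}(T_p)c_{d-1}(X)+c_{a-2}(T_p)c_d(X)$. By (\ref{eq:roots}), the direct images of $c_{a-1}(T_p)$, $c_1(T_p)c_{a-1}(T_p)$ and $c_1(T_p)c_{a-2}(T_p)$ are $a$, $\sum_{i,j}(\xi_i-\xi_j)=0$ and $a\binom a2$.
\end{proof}

The following statement is the analogue of the lifting lemma of \cite[Section 4]{ORS}.

\begin{lemma}\label{lem:lift}
Let $V$ be a vector bundle on $Y$ which restricts to a sum of copies of $\cO(d)$ on every $p$-line. Then $\P(V)$ has a projective bundle structure whose fibers map isomorphically onto those of $p$.
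\end{lemma}

\begin{proof}
A bundle on a projective space which is trivial on all lines is trivial, as one sees by blowing up a point. So $\mathcal End(V)$ is trivial on the fibers of $p$, and descends to an Azumaya algebra on $X$. Hence $\P(V)=Y\times_XX'$ for a Severi--Brauer scheme $X'\to X$, and we take the projection to $X'$.
\end{proof}

\begin{remark}\label{rem:forms}
Let $N$ be a line bundle of degree two on $p$-lines. Since $H^0(\P(E),\Omega(2))=\bigwedge^2E$ for a vector space $E$, a section $s$ of $\Omega_p\otimes N$ defines an $N$-valued alternating form on $\cE_p^\vee$, constant along the fibers. In each fiber the zero scheme of $s$ is the projectivized radical of the form. If $s$ has no zeros, then $a$ is even and $2K_p+aN\equiv0$. If all the radicals have dimension one, then the zero scheme is a section $\Sigma$ of $p$. In this case the induced form on $T_p|_\Sigma$ is nondegenerate, so $2K_p+(a-1)N\equiv 0$ on $\Sigma$.
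\end{remark}

\subsection{Chains and residues}
Let $p_i:Y\to X_i$, $i\in I=\{1,\dots,n\}$, be projective bundle structures of relative dimensions $r_i$. We replace the subscript $p_i$ by $i$, and denote by $\ell_i$ the numerical class of an $i$-line.

\begin{definition}
The structures are \emph{independent} if the $\ell_i$ are linearly independent. We say that $Y$ is a \emph{system of rank $n$} if the $\ell_i$ form a basis of $N_1(Y)$.
\end{definition}

A \emph{chain} of type $f=(i_1,\dots,i_m)$ is a sequence of points $v_0,\dots,v_m$ with $p_{i_k}(v_{k-1})=p_{i_k}(v_k)$ for all $k$. It is a \emph{gallery} if consecutive points are distinct. These chains form a smooth variety $\cB_f$. Those starting at a point $o$ form a tower of projective bundles $\cB_f(o)$, with end map $e:\cB_f(o)\to Y$. For $J\subset I$, the \emph{$J$-residue} of $o$ is the set of ends of the chains that start at $o$ and whose type is a word in $J$.

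\begin{lemma}\label{lem:residues}
If the structures are independent, every $J$-residue is a smooth closed subvariety, and the $p_j$, $j\in J$, make it a system. A system $Y$ is a single $I$-residue. Its odd cohomology vanishes, $\dim H^2(Y)=n$, and a class of positive degree which is a pullback from every $X_i$ is zero.
\end{lemma}

\begin{proof}
The sets $e(\cB_f(o))$ are closed and irreducible, and grow when $f$ is prolonged. So the residue $S$ is one of them. As $p_j$ is smooth, $S=p_j^{-1}(p_j(S))$ as reduced schemes. Thus the singular locus of $S$ is a union of fibers of each $p_j$, and so it is empty.

The map $e^*$ is injective on $H^*(S)$, so the odd cohomology of $S$ vanishes. A class coming from every $p_j(S)$ has the same pullback by all the points of the chain, the first of which is constant. Hence it is zero if it has positive degree. This applies to the classes of $H^2(S)$ vanishing on all the $\ell_j$, so $S$ is a system and $\dim H^2(S)=|J|$.

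Finally, the general $I$-residues are the fibers of a proper morphism defined on an open subset of $Y$ \cite[IV.4.16]{Ko}. If the target were not a point, some effective divisor would miss a general residue, and would have degree zero on every $\ell_i$. This is impossible in a system.
\end{proof}

For $i\neq j$ set $c_{ij}:=K_i\cdot\ell_j$. The \emph{type} of a $j$-line $\ell$, with respect to $p_i$, is the splitting type of $\Omega_i|_\ell$. Its entries add up to $c_{ij}$, and we denote by $z(\ell)$ the number of zero entries. A \emph{parallel} of $\ell$ is a lift of $p_i|_\ell$ to $Y$ which is again a $j$-line. A \emph{square} is a morphism $\P^1\times\P^1\to Y$ mapping the lines of the two rulings isomorphically onto $i$-lines and $j$-lines.

\begin{lemma}\label{lem:types}
In a system, the entries of every type are nonnegative. The parallels of $\ell$ are parametrized by $\P^{z(\ell)}$, and the resulting map $\ell\times\P^{z(\ell)}\to Y$ embeds the second factor linearly in fibers of $p_i$. So $\ell$ lies in a square if and only if $z(\ell)>0$. If a square exists, then $c_{ij}=c_{ji}$.
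\end{lemma}

\begin{proof}
Passing to a residue, we may assume that $n=2$. Let $y$ be the class with $y\cdot\ell_i=1$ and $y\cdot\ell_j=0$. It is the pullback of an ample class of $X_j$. On $\P(\cE_i|_\ell)$ it is the tautological class, because it vanishes on the diagonal section. So $\cE_i|_\ell$ is nef, and splits as $\cO\oplus\Omega_i|_\ell$. The parallels of $\ell$ correspond to its quotients isomorphic to $\cO$.

For the last assertion (cf. \cite[Lemma 2.7]{RZ}), evaluate $\ch_2(T_Y)$ on a square. Classes coming from $H^4(X_i)$ or $H^4(X_j)$ vanish on it. Hence (\ref{eq:roots}) gives $-c_{ij}$ when applied to $p_i$, and $-c_{ji}$ when applied to $p_j$.
\end{proof}

\subsection{Systems of $\P^1$-bundles}
The following theorem is known \cite{OSWW,OSW,GS}. We include a proof which works in all characteristics. Its first step follows \cite{OSWW}. The identity of Step 3 is, for $G/B$, the one of Fomin and Zelevinsky \cite[Theorem 1.17]{FZ}.

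\begin{theorem}\label{thm:flag}
A system with $r_i=1$ for all $i$ is isomorphic to the complete flag variety $G/B$ with Cartan integers $-K_i\cdot\ell_j$.
\end{theorem}

\begin{proof}
\emph{Step 1: The Weyl group.}
Set $\alpha_i=-K_i$ and $s_i(L)=L-(L\cdot\ell_i)\alpha_i$. By Lemma \ref{lem:types}, $(\alpha_i\cdot\ell_j)$ is a generalized Cartan matrix. Let $W$ be its Weyl group. In K-theory, $p_i^*Rp_{i*}$ acts on line bundles as the Demazure operator
$$D_i(e^L)=(e^L-e^{s_iL-\alpha_i})/(1-e^{-\alpha_i}),$$
so $D_i$ preserves $\chi(Y,\cdot)$. In particular $\chi(s_iL-\alpha_i)=-\chi(L)$, and the polynomial $L^{\dim Y}$ is anti-invariant under $W$. It is then divisible by every real coroot. So there are finitely many real coroots, and the matrix is of finite type \cite[Proposition 4.9]{Kac}.

Let $f=(i_1,\dots,i_N)$ be a reduced word for the longest element $w_0$. Then $D_{i_1}\cdots D_{i_N}(e^L)$ is given by Weyl's character formula \cite{De}. By base change its rank is $\chi(\cB_f(o),e^*L)$, which is therefore a polynomial of degree $N$ in $L$. Its Chern character is a $W$-invariant polynomial in divisor classes. Since $\alpha_i^2$ comes from $X_i$, such a class comes from every $X_i$, and so it is constant by Lemma \ref{lem:residues}. Riemann--Roch gives
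$$\chi(Y,L)=\chi(\cO_Y)\,\chi(\cB_f(o),e^*L).$$
Hence $\dim Y=N$ and $\chi(\cO_Y)\deg e=1$, so $e:\cB_f(o)\to Y$ is birational.

\medskip\noindent\emph{Step 2: Opposite points.}
Let $\partial_k\subset\cB_f(o)$ be the divisor $v_{k-1}=v_k$. We have $v_k^*L\equiv v_{k-1}^*(s_{i_k}L)+(L\cdot\ell_{i_k})\partial_k$, so
$$e^*L\equiv\textstyle\sum_k(L\cdot s_{i_N}\cdots s_{i_{k+1}}\ell_{i_k})\,\partial_k .$$
For $L$ ample all the coefficients are positive, since $f$ is reduced. A contracted curve through a gallery would then miss every $\partial_k$. This is impossible, because the galleries form an iterated $\mathbb A^1$-bundle, that is, an affine space. By Zariski's main theorem, a gallery of type $f$ is the only chain of that type with the same ends, and $Y$ contains $\mathbb A^N$ as an open set. In particular line bundles on $Y$ and on $Y\times Y$ are determined by their numerical classes.

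Apply this to an $\{i,j\}$-residue, where the longest element has two alternating reduced words, of length $m$. For either word, the ends of the galleries from $o$ are the points not reached by an alternating chain of length $m-1$. So braid moves do not change the ends of galleries. Therefore the set $C_w\subset Y\times Y$ of pairs joined by a gallery of a given reduced type depends only on the element $w\in W$ that the type represents.

A shortest chain joining two points is a gallery of reduced type, since otherwise braid moves would produce two equal consecutive letters. Hence the complement of $C_{w_0}$ is the union of the sets $\Theta_i:=\overline{C_{w_0s_i}}$. Here $\Theta_i$ is the image of $\cB_g$, for any reduced word $g$ of $w_0s_i$.

The birational map $\cB_{(g,i)}\to Y\times Y$ is a base change of $\cB_g\to Y\times X_i$. So $\Theta_i$ is a prime divisor of degree one on the $i$-lines of the second factor. It has degree zero on the $j$-lines, $j\ne i$, because $g$ may be chosen to end with $j$. Exchanging the factors sends $\Theta_i$ to $\Theta_{i^*}$, where $s_{i^*}=w_0s_iw_0$. We obtain line bundles $L_i$ with $L_i\cdot\ell_j=\delta_{ij}$, and equations $\Delta_i\in H^0(L_{i^*}\boxtimes L_i)$ of $\Theta_i$.

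\medskip\noindent\emph{Step 3: A determinantal identity.}
Set $E_i=p_{i*}L_i$. For $j\neq i$ the bundle $L_j$ descends to $X_i$, and we fix isomorphisms $\det E_i\simeq\bigotimes_{j\ne i}L_j^{c_{ij}}$. A \emph{decorated point} is a point of $Y$ with a nonzero vector in each $L_j^\vee$. Its $i$-th vector lies in a fiber of $E_i^\vee$, and the others define an area form on this plane.

An \emph{$i$-step} $v\to v'$ moves the point along its $i$-line, keeps the vectors of index $j\ne i$, and replaces the $i$-th vector by one spanning area $1$ with it. The $i$-steps from $v$ form an affine line, isomorphic to the $i$-line with the initial point removed.

We view the $\Delta_i$ as functions of two decorated points. For an $i^*$-step $u\to u'$ and an $i$-step $v\to v'$ we claim that
\begin{equation}\label{eq:FZ}
\Delta_i(u,v)\Delta_i(u',v')-\Delta_i(u',v)\Delta_i(u,v')=\kappa_i\textstyle\prod_{j\ne i}\Delta_j(u,v)^{c_{ij}}
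\end{equation}
with $\kappa_i\in\Bbbk^*$. The left side is the determinant of $\Delta_i$, seen as a section of $E_{i^*}\boxtimes E_i$, and does not depend on $u',v'$. If $(u,v)\in C_{w_0}$, take for $u'$ the second point of the gallery of type $(i^*,g)$ from $u$ to $v$. Then $(u',v)\in\Theta_i$ and $(u',v')\in C_{w_0}$, so the determinant is not zero. Its divisor is thus a combination of the $\Theta_j$, and the degrees on the second factor give the multiplicities $c_{ij}$. This proves the claim. Rescaling the area forms used in the second variable, we may assume that $\kappa_i=1$.

\medskip\noindent\emph{Step 4: Conclusion.}
Choose $u_0,v_0$ with $\Delta_j(u_0,v_0)=1$ for all $j$. Consider general sequences of steps $u_0,\dots,u_N$ of type $(i_1^*,\dots,i_N^*)$ and $v_0,\dots,v_N$ of type $f$. Set $F_j(k,l)=\Delta_j(u_k,v_l)$. None of these functions is identically zero, as we see by degenerating to the constant chains. Put $t_l=F_{i_l}(0,l)$ and $t'_k=F_{i_k}(k,0)$.

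The linear form $\Delta_{i_l}(u_0,\cdot)$ does not vanish on $v_{l-1}$, so $t_l$ is an affine coordinate on the line of steps from $v_{l-1}$. Hence $v_N$ identifies the function field of $Y$ with $\Bbbk(t_1,\dots,t_N)$.

Now $F_j(k,l)$ equals $F_j(k-1,l)$ if $i_k\ne j$, it equals $F_j(k,l-1)$ if $i_l\ne j$, and it is computed by (\ref{eq:FZ}) if $i_k=i_l=j$. So $F_j(N,N)$ is a rational function of $(t',t)$ which depends only on $f$ and on the Cartan matrix.

The sections $\Delta_j(u,\cdot)$ span a base point free subsystem of $|L_j|$. Together these systems define a finite morphism from $Y$ to a product of projective spaces. In the coordinates $t$, it is given by the functions $F_j(N,N)(t',\cdot)$ for general $t'$. Since $Y$ is the normalization of the image in $\Bbbk(t_1,\dots,t_N)$, it is determined by the Cartan matrix. As $G/B$ is a system with the same matrix, $Y\simeq G/B$.
\end{proof}

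\section{Setup}\label{sec:setup}

We call a system \emph{standard} if it is isomorphic to $G/P\times\Ott^s$, where $s\ge0$ and $G/P$ is rational homogeneous, possibly a point. Its structures are then its elementary contractions.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $Y$ be a smooth projective variety of Picard number $n$ over an algebraically closed field of arbitrary characteristic. If $Y$ has $n$ independent projective bundle structures, then $Y\simeq G/P\times\Ott^s$, with $G/P$ rational homogeneous and $s\geq 0$.
\end{theorem}

\begin{remark}\label{rem:list}
Two different structures are always independent. For $n=2$, an inspection of the Dynkin diagrams shows that $Y$ is $\P^r\times\P^{r'}$, or $\Ott$, or one of
$$\begin{array}{c}
{\rm A}_l(1,l),\quad {\rm A}_l(r,r+1),\quad {\rm B}_3(1,3),\quad {\rm B}_l(l-1,l),\\[2pt]
{\rm C}_l(r,r+1),\quad {\rm D}_l(l-1,l),\quad {\rm F}_4(2,3),\quad {\rm G}_2(1,2).
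\end{array}$$
\end{remark}

\begin{remark}
It is not enough to require that the \emph{reduced} fibers be projective spaces. In characteristic $\nu>l\geq2$, the smooth divisor $\sum x_iy_i^\nu=0$ in $\P^l\times\P^l$ has this property, and it is not Fano.
\end{remark}

For a system of rank two we will write
$$X\stackrel{p}{\longleftarrow}Y\stackrel{q}{\longrightarrow}Z,$$
with fibers $\P^{a-1}$ and $\P^{b-1}$, respectively. We set $c=K_p\cdot\ell_q$ and $c'=K_q\cdot\ell_p$, and denote by $x,y$ the rational classes dual to $\ell_q,\ell_p$. They come from ample classes on $X$ and $Z$, and
$$-K_p\equiv ay-cx,\quad -K_q\equiv bx-c'y,\quad -K_X\equiv(b+c)x,\quad -K_Z\equiv(a+c')y .$$
The formal roots of (\ref{eq:roots}) are denoted by $\xi_i$ for $(p,y)$ and by $\xi'_i$ for $(q,x)$. Thus $\sum\xi_i=cx$ and $\sum\xi_i'=c'y$. A type is \emph{balanced} if all its entries are equal, and exponents denote repeated entries.

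\begin{proposition}\label{prop:pairs}
Up to exchanging $p$ and $q$, a system of rank two satisfies one of the following.
\begin{enumerate}
\item[(i)] $c=c'=0$.
\item[(ii)] There are no squares, and all the $q$-lines have type $(1^{a-1})$. The $p$-lines have a common type, which is balanced or equal to $(1^{b-2},2)$.
\item[(iii)] $a\ge b\ge3$, $0<c=c'\le a-2$, and all the $q$-lines have type $(0^{a-1-c},1^c)$.
\item[(iv)] $a=b=3$, $c=c'=2$, there is a square, and $Y\simeq\Ott$.
\end{enumerate}
\end{proposition}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Some preliminary results}
Until Proposition \ref{prop:pairs} is proved, $Y$ is a system of rank two. The first part of the next lemma, and the maximum principle used to prove it, are due to Rampazzo and Zhang in the case of roofs \cite[Lemma 2.4]{RZ}.

\begin{lemma}\label{lem:ineq}
We have $cc'<ab$ and
\begin{equation}\label{eq:mean}
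(ab-cc')\langle x\rangle=a\tbinom b2+c'\tbinom a2 .
\end{equation}
Assume moreover that $a,b\ge3$, $\sum\xi_i^2=\epsilon x^2$ and $\sum\xi_i'^2=\epsilon'y^2$. Then $\theta\theta'\le ab$, where
$$\theta=c^2/a+|\epsilon-c^2/a|,\qquad \theta'=c'^2/b+|\epsilon'-c'^2/b| .$$
\end{lemma}

\begin{proof}
Lemma \ref{lem:mean} gives $\langle ay-cx\rangle=\binom a2$ and $\langle bx-c'y\rangle=\binom b2$. This proves (\ref{eq:mean}), and shows that $cc'\neq ab$.

Choose graded polynomial presentations $R=\C[x,\dots]\to H^*(X)$ and $R'=\C[y,\dots]\to H^*(Z)$, graded by half the cohomological degree. By (\ref{eq:roots}), the map $R\otimes R'\to H^*(Y)$ is onto. Its kernel has a finite set $\Phi_p$ of homogeneous generators, consisting of:
\begin{itemize}
\item generators of the kernel of $R\to H^*(X)$;
\item a monic lift $g(y)\in R[y]$ of $\prod(y-\xi_i)$;
\item an element $u-\phi_u$, with $\phi_u\in R[y]$, for each variable $u\neq y$ of $R'$.
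\end{itemize}
We choose $g$ so that the sum of its roots is $cx$. Under the additional assumption, we also require the sum of their squares to be $\epsilon x^2$. Define $\Phi_q$ symmetrically.

For $\eta>0$, let $K_\eta$ be the set of complex points of ${\rm Spec}(R\otimes R')$ at which all the elements of $\Phi_p\cup\Phi_q$ have modulus at most $\eta$. The origin is the only common zero of $\Phi_p$. By homogeneity, the $K_\eta$ are compact neighborhoods of it, which shrink to it as $\eta\to0$. Let $M_x,M_y>0$ be the maxima of $|x|,|y|$ on $K_\eta$, and pick $w\in K_\eta$ with $|x(w)|=M_x$.

Keep the $R$-coordinates of $w$ fixed, and let $y_1,\dots,y_a$ be the solutions of $g(t)=g(y(w))$, with multiplicities. Each $y_i$ is the $y$-coordinate of a point $w_i$ at which $\Phi_p$ takes the same values as at $w$. In particular $w_i\to0$ as $\eta\to0$. An element $\psi\in\Phi_q$ can be written as $\sum_{\phi\in\Phi_p}a_\phi\phi$, so
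$$\psi(w_i)-\psi(w)=\textstyle\sum_\phi(a_\phi(w_i)-a_\phi(w))\phi(w)=o(\eta).$$
Thus $w_i\in K_{(1+\delta)\eta}$, where $\delta\geq0$ tends to $0$ with $\eta$. Weighted scaling by $(1+\delta)^{-1}$ sends this set into $K_\eta$, and so $|y_i|\le(1+\delta)M_y$.

Since $\sum y_i=cx(w)$, we get $cM_x\le a(1+\delta)M_y$. Multiplying by the symmetric inequality and letting $\eta\to0$ gives $cc'\le ab$.

Under the additional assumption we also have $\sum y_i^2=\epsilon x(w)^2$, because $a\ge3$. If $\bar y$ is the mean of the $y_i$, then
$$\theta M_x^2=a|\bar y|^2+\big|\textstyle\sum(y_i-\bar y)^2\big|\le\sum|y_i|^2\le a(1+\delta)^2M_y^2,$$
and we conclude in the same way.
\end{proof}

\begin{lemma}[{cf. \cite[Lemma 2.6]{RZ}}]\label{lem:lines}
Assume that $c<a$. Then every nonconstant map $f:\P^1\to X$ of $x$-degree at most one is birational onto its image, and is the projection of a $q$-line.
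\end{lemma}

\begin{proof}
Take $f$ of minimal degree $d\le1$. A minimal section of the pullback of $p$ has $K_p$-degree $\geq 0$, so its $y$-degree satisfies $d'\le cd/a<1$. Suppose that $d'>0$. Project this section to $Z$ and take a minimal section of $q$ over it. The new curve has $x$-degree at most $c'd'/b<d$, hence zero. So it lies in a fiber of $p$ and $d'$ is an integer, a contradiction. Thus $d'=0$, and the section is a $q$-line. The minimal degree is then $1$, which excludes multiple covers.
\end{proof}

Assume that $c<a$, and let $M$ be the projective scheme of genus zero stable maps to $X$ of $x$-degree one \cite{AO}. By the lemma, these maps have irreducible source and no automorphisms, even infinitesimal ones. They are free, because $T_Y$ is nef on $q$-lines. So $M$ is smooth of dimension $\dim X+b+c-3$, it has a universal $\P^1$-bundle $\pi:U\to M$, and the evaluation $\ev:U\to X$ is smooth of relative dimension $b+c-2$.

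The natural map $\cM_q\to M$ is onto, and its fibers are the spaces of parallels. The fibers of $\ev$ are irreducible, being images of those of $\cU_q\to X$.

Set $h=\pi_*(x^2)$. It is ample on $M$: a multiple is represented by the base point free family of divisors of curves meeting a linear section of codimension two, and it is positive on curves. From $\pi_*(K_\pi^2)=0$ we get $K_\pi\equiv h-2x$.

\begin{lemma}\label{lem:squares}
Assume that there is a square, that $a\ge b$ and that $c=c'\ge2$. Then $b\geq 3$, $c<a$, and
$$\textstyle\sum\xi_i^2=(c-2m)x^2,\qquad\sum\xi_i'^2=(c-2m')y^2$$
for some integers $m,m'$. Moreover $z\le1$ for all $p$-lines and $q$-lines.
\end{lemma}

\begin{proof}
The lines of the square have both zero and nonzero entries, so $b\ge3$. Lemma \ref{lem:ineq} gives $c<a$.

The subspaces $H^4(X)$ and $H^4(Z)$ of $H^4(Y)$ have codimension two, and they meet in $0$ by Lemma \ref{lem:residues}. They vanish on the square, whereas $xy$ does not. So $\dim H^4(Y)\le3$, and these subspaces are spanned by $x^2$ and $y^2$. This defines $m$ and $m'$. On a plane in a fiber of $q$ we have $m=c_2(\cE_p)-\binom c2$, so $m$ is an integer, and so is $m'$.

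\emph{We claim that $m\ne c$} (compare with \cite[Section 2.6]{RZ}). Computing $\ch_2(T_Y)$ through $p$ and through $q$, we find $2\,\ch_2(T_X)=(b-c+2m)x^2$. Grothendieck--Riemann--Roch applied to $T_M=R\pi_*(\ev^*T_X-T_\pi)$ gives $-K_M\equiv(b+m)h$. Setting $d=b+c-2$, it follows that
$$-K_{\ev}\equiv(b+m-1)h-dx .$$
If $m=c$, then on each fiber of $\ev$ the anticanonical class is $d+1$ times the ample line bundle $K_\pi$. By the theorem of Kachi and Koll\'ar \cite{KK}, valid in all characteristics, a smooth projective $d$-fold with this property is $\P^d$. Applying Lemma \ref{lem:mean} to $\pi$ and $\ev$, we get $\langle2x-h\rangle=1$ and $\langle(d+1)h-dx\rangle=\binom{d+1}2$. Hence $\langle x\rangle=(b+c-1)/2$, and (\ref{eq:mean}) becomes
$$c(b+c-1)=a(b-a+1).$$
The left side exceeds $b$ and the right side does not. The claim follows.

Let $\cS\to Y$ be a morphism from a projective threefold whose images in $X$ and $Z$ have dimension at most two. Evaluating $\ch_3(T_Y)$ on $\cS$ through $p$ and through $q$, we get
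\begin{equation}\label{eq:ch3}
(c-m)\,x^2y\cdot\cS=(c-m')\,xy^2\cdot\cS .
\end{equation}
A $p$-line with $z\ge2$ gives such a threefold $\P^1\times\P^2$, with $x^2y=1$ and $xy^2=0$. This contradicts the claim. In the same way, a $q$-line with $z\ge2$ forces $m'=c$. To exclude it, we only need some $\cS$ with $x^2y\cdot\cS\neq0$.

Consider the nonempty locus $\{z>0\}\subset\cM_q$. If $c\le a-2$, it is everything. If $c=a-1$, then $\chi(T_p|_\ell)=0$ and the locus is defined by a determinant. So its dimension is at least $\dim Z+2(b-2)-1\ge a$, while the fibers of $\cM_q\to M$ have dimension less than $a$. We can therefore map a smooth complete curve $T$ to this locus, with nonconstant image in $M$.

Let $\pi:C\to T$ be the family of lines. A rank two subbundle $V^\vee\subset\pi_*\cE_p^\vee$ gives a surjection $\cE_p|_C\to\pi^*V$, and so a family of squares
\begin{equation}\label{eq:S}
\cS=C\times_T\P(V)\to Y .
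\end{equation}
Its maps to $X$ and $Z$ factor through $C$ and $\P(V)$, and $y$ is its tautological class over $C$. Hence $x^2y\cdot\cS=x^2\cdot C>0$.
\end{proof}

In the next lemma, the lines with $z=1$ are called \emph{jumping lines}.

\begin{lemma}\label{lem:ott}
In the situation of Lemma \ref{lem:squares}, assume that $c=a-1$. Then $a=b=3$, $m=m'=1$ and $Y\simeq\Ott$. Moreover $p$ and $q$ have a common section $\Sigma$, and the jumping lines are those meeting $\Sigma$. In $\cM_q$ they form a reduced divisor of class $-c_1(R\pi_*T_p)$.
\end{lemma}

\begin{proof}
We first describe $\cM_q\to M$, as in \cite[Proposition 2.9]{RZ}. Both varieties are smooth of the same dimension, and the map is an isomorphism away from the jumping lines. Over the completed local ring of $M$ at the image of a jumping line $\ell$, the pullback of $p$ is $\P(E)$, for a deformation $E$ of $\cE_p|_\ell$. There $\cM_q$ parametrizes the nonzero sections of $E^\vee$ along the curves, up to scalars.

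As $h^0(\ell,E^\vee)=2$ and $h^1(\ell,E^\vee)=1$, it is locally a hypersurface $g_0u_0+g_1u_1=0$ in $M\times\P^1$. Its smoothness means that $dg_0$ and $dg_1$ are independent. So $\cM_q\to M$ is the blowup of a smooth center of codimension two, and the jumping lines form the exceptional divisor $D$. By Grothendieck--Riemann--Roch,
$$D\equiv K_{\cM_q/M}\equiv-c_1(R\pi_*T_p)\equiv mh-y .$$
Since $D$ is effective, $m\ge1$. In the notation of Lemma \ref{lem:ineq} we then have
$$\theta=a-3+2m+2/a .$$
The inequality $c^2<ab$ leaves the cases $b=a-1$ and $b=a$.

Suppose that $b=a-1=c$. Then $\theta>b$ and $\theta'=b+2|m'|$, so $\theta\theta'\le ab$ forces $m'=0$, and then $m=1$. The jumping lines of a fiber of $q$ thus contain a hyperplane section of the Grassmannian, and so they contain a pencil $T$. On the corresponding threefold (\ref{eq:S}) the classes $x,y$ are integral, and $x^2y=1$. By (\ref{eq:ch3}), $c$ divides $c-1$, which is absurd.

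So $b=a$, and the above applies to both structures. Since
$$(a-1+2/a)(a+1+2/a)>a^2,$$
Lemma \ref{lem:ineq} gives $m=m'=1$. The inverse image of $D$ in $\cU_q=\P(\Omega_q)$ has class $K_\pi+2x-y$. So it is defined by a section $s$ of $\Omega_q\otimes N$, with $N\equiv2x-y$. As this divisor is smooth, $s$ is transversal to the zero section. Its zero locus $\Sigma$, if not empty, is smooth, and its normal bundle has first Chern class $K_q+(b-1)N\equiv(b-2)x$.

A point lies in $\Sigma$ if and only if all the $q$-lines through it are jumping. Since $z\le1$, squares give a bijective algebraic correspondence between the jumping $q$-lines and the jumping $p$-lines through a point. Counting dimensions, $\Sigma$ does not change when $p$ and $q$ are exchanged. Comparing the two expressions for its normal bundle, we get $x\equiv y$ on $\Sigma$. In particular $q|_\Sigma$ is finite, so the alternating forms of Remark \ref{rem:forms} have radicals of dimension at most one.

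If $b$ is even, then $2K_q+bN\equiv0$, that is $2(b-1)=b$, which is false. So $b$ is odd and $\Sigma$ is a section of $q$, and symmetrically of $p$. On it,
$$0\equiv2K_q+(b-1)N\equiv(b-1)y-2x .$$
Hence $b=3$, and the jumping lines of a fiber are those through its point of $\Sigma$.

Now $D$ is a $\P^1$-bundle over $Z$ and over the center of the blowup, so it is a system. On the fibers of the second map $K_{D/Z}$ has degree $-2+5=3$, because $-K_Z\equiv5y$. By Theorem \ref{thm:flag}, $D$ is the flag variety of type ${\rm G}_2$, and $Z$ is its contraction of index five, namely $Q^5$. By symmetry $X\simeq Q^5$.

The fibers of $q$ map isomorphically onto planes of $X$. So $Y$ is the pullback of the universal plane by a morphism $Z\to Q^6$. The universal rank three bundle has determinant $\cO(2)$ and $c'=2$, so $\cO(1)$ pulls back to $y$. As $y^5=2$, the image is a hyperplane section of $Q^6$. It spans a $\P^6$, so the morphism is given by the complete system $|y|$ and is an embedding. Thus $Y\simeq\Ott$.
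\end{proof}

The variety $\Ott$ does satisfy the hypotheses of this lemma. Its bases have index five, so $c=c'=2$. In a fiber $\P^3$ of ${\rm B}_3(1,3)\to Q^5$, the pencils of planes containing a line form a divisor in the Grassmannian of lines of $\P^3$. One of them lies in the plane cut by $\Ott$, and gives a square.

\begin{proof}[Proof of Proposition \ref{prop:pairs}]
Assume that there is a square, so that $c=c'$, and let $a\ge b$. If $c=0$ we are in case (i). If $c=1$, then $b\geq3$ and we are in case (iii). If $2\le c\le a-2$, then every $q$-line has $1\geq z\ge a-1-c$ by Lemma \ref{lem:squares}. So its type is $(0,1^{a-2})$, and (iii) holds again. If $2\le c=a-1$, Lemma \ref{lem:ott} gives (iv).

Assume now that there are no squares. All entries are then positive, so $c\ge a-1$ and $c'\ge b-1$. Since $cc'<ab$, we may assume that $c=a-1$, and then all the $q$-lines have type $(1^{a-1})$. Let $\ell$ be a $p$-line, of type $(d_1,\dots,d_{b-1})$. It is enough to show that this type is balanced or $(1^{b-2},2)$, because the sum $c'$ then determines it.

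If $a>2$, Lemma \ref{lem:lift} lifts $q$ to $\cU_p$. Replace $Y$ by a residue of $\cU_p$ with respect to $\pi$ and to this lift, containing the fiber of $\pi$ over $\ell$. This does not change the type of $\ell$, so we may assume that $a=2$ and $c=1$.

Then $\cE_p$ restricts to $\cO(1)\oplus\cO$ on the fibers of $q$. So $E:=q_*\cE_p$ is locally free of rank $b+1$, and we have an exact sequence
\begin{equation}\label{eq:double}
0\to\Omega_q\otimes\Omega_p\to q^*E\to\cE_p\to0 .
\end{equation}
Over each point of $Z$, the induced map $Y\times_XY=\P(\cE_p)\to\widetilde Y:=\P(E)$ is the blowup of a point of $\P^b$. It contracts exactly the curves of the diagonal that are contracted by $q$. Hence the exchange of the factors descends to $\widetilde Y$, which is thus a $\P^b$-bundle over $Z$ in two ways. The map $\ell\times\ell\to\widetilde Y$ is a square. In particular the two structures differ, and $\widetilde Y$ is a system of rank two.

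We have $\cE_p|_\ell=\cO(-1)^{\oplus2}$ and $d_i\geq1$, so (\ref{eq:double}) splits on $\ell$. Therefore the lines of this square have type $(0,d_1-1,\dots,d_{b-1}-1)$. By the first part of the proof, applied with equal relative dimensions, this is one of $(0^b)$, $(0^{b-1},1)$, $(0,1^{b-1})$, $(0,2)$. So the type of $\ell$ is one of $(1^{b-1})$, $(1^{b-2},2)$, $(2^{b-1})$, $(3)$.
\end{proof}

We will also need a splitting criterion, for systems of any rank.

\begin{lemma}\label{lem:product}
Let $Y$ be a system, with $I=J\sqcup J'$ and $c_{jk}=0$ for all $j\in J$, $k\in J'$. If the $J$-residue $S$ and the $J'$-residue $S'$ of a point $o$ are standard, then $Y\simeq S\times S'$.
\end{lemma}

\begin{proof}
We first show that in a standard system some end map $e:\cB_f(o)\to Y$ has a rational section, so that $e_*\cO=\cO$. This property passes to products. For $G/P$ it follows from Step 1 of Theorem \ref{thm:flag}, since chains in $G/B$ project to chains in $G/P$, and $G/B\to G/P$ has a rational section.

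In $\Ott$, the fourfold $\cB_{(p,q)}(o)$ has $x^4=(c^2+c-2m')/2=2$. So it maps birationally onto a hyperplane section $H$ of $X$, and $\cB_{(p,q,p)}(o)$ is birational to $p^{-1}(H)$. The generic fiber of $p^{-1}(H)\to Z$ is a line in a plane, so the word $(p,q,p,q)$ works.

It follows that a vector bundle on $S'$ which is trivial on the fibers of all the structures is trivial. Indeed it descends to each base, so its pullback by $e$ is trivial, and we push forward.

Call a morphism $\phi:T\times S'\to Y$ \emph{horizontal} if it sends the $k$-lines of each $\{t\}\times S'$ to curves of class $\ell_k$, for all $k\in J'$. In this case, for $j\in J$, the bundle $\phi^*\cE_j$ is trivial on each $\{t\}\times S'$. So it is a pullback from the variety $T$, together with its quotient $\cO$. Then $\P(\phi^*\cE_j)=T_1\times S'$, where $T_1\to T$ is a projective bundle with a section. The natural map $T_1\times S'\to Y$ extends $\phi$, and it is horizontal because $T_1$ is connected.

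Starting with $T$ a point, we obtain horizontal morphisms $\cB_f(o)\times S'\to Y$ extending $e$, for every word $f$ in $J$. Choose $f$ with $e_*\cO=\cO_S$. Curves contracted by $e$ are contracted over every point of $S'$, so the morphism descends to $\mu:S\times S'\to Y$.

The map $\mu$ is finite, since it is so on both factors. For each $i\in I$ it sends the fibers of the $i$-th structure isomorphically onto fibers of $p_i$. So it is onto, hence flat, and it is the base change of a morphism to $X_i$. Thus $\mu_*\cO$ comes from every $X_i$, and its Chern character is constant by Lemma \ref{lem:residues}. Riemann--Roch gives $1=\chi(\cO_{S\times S'})=\deg\mu\cdot\chi(\cO_Y)$, so $\mu$ is an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We argue by induction on $\sigma=\sum_i(r_i-1)$, for systems of all ranks at once. The case $\sigma=0$ is Theorem \ref{thm:flag}, so we assume that $\sigma>0$.

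\medskip\noindent\emph{Step 1: If some residue of rank two is as in case {\rm(iv)} of Proposition \ref{prop:pairs}, then $Y$ is standard.}

\medskip
Let it be a $\{1,2\}$-residue. On $2$-lines we have $\chi(T_1)=0$, so those with $z>0$ are the zeros of the canonical section of $(\det R\pi_*T_1)^{-1}$ on $\cM_2$. By Lemma \ref{lem:ott} this line bundle has degree one on some of the planes that are the fibers of $\cM_2\to X_2$, hence on all of them. So every $\{1,2\}$-residue contains a square, and Lemma \ref{lem:ott} applies to all of them.

The canonical section therefore cuts a line on each of these planes, and so it defines a section $\Sigma\subset Y$ of $p_2$. The symmetric construction gives a section of $p_1$. It has the same image, because this holds in each residue. Hence both $T_1|_\Sigma$ and $T_2|_\Sigma$ are isomorphic to the normal bundle of $\Sigma$, and $K_1\equiv K_2$ on $\Sigma$.

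Let $\ell$ be a $k$-line, $k\ge3$. Since $\cE_1|_\ell$ is nef, the lift of $p_1|_\ell$ to $\Sigma$ has class $\ell_k+t\ell_1$ with $t\ge0$. Intersecting with $K_1-K_2$ we get $c_{1k}-c_{2k}=5t$. By symmetry $c_{2k}-c_{1k}\ge0$ as well, so $t=0$.

The lift is then a $k$-line contained in $\Sigma$. On it $T_1$ and $T_2$ are quotients of the nef bundle $T_Y$, which forces $c_{1k}=c_{2k}=0$. The $\{3,\dots,n\}$-residues are standard by induction, and we conclude by Lemma \ref{lem:product}.

\medskip\noindent\emph{Step 2: Choice of a structure to be refined.}

\medskip
From now on case (iv) does not occur. Cases (i), (ii) and (iii), and the types they prescribe, are distinguished by the numbers $a,b,c,c'$. So for a given pair of indices they do not depend on the residue. Choose $i$ with $r_i$ minimal among the values $\ge2$. Then each $j\ne i$ satisfies one of the following:
\begin{enumerate}
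\item[(a)] $\Omega_i$ is balanced on all the $j$-lines;
\item[(b)] $\Omega_i$ has type $(1^{r_i-1},2)$ on all the $j$-lines, and $\Omega_j$ has type $(1^{r_j})$ on all the $i$-lines;
\item[(c)] $c_{ij}>0$, and $\Omega_j$ has type $(0^z,1^{r_j-z})$ on all the $i$-lines, for some $z>0$.
\end{enumerate}
For (c), note that in case (iii) we have $r_j\ge2$, and hence $r_j\ge r_i$.

In case (a), Lemma \ref{lem:lift} lifts $p_j$ to $\cU_i$. In case (c), composition with $p_j$ maps $\cU_i$ to the space of pointed stable maps to $X_j$. The maps obtained have no automorphisms, by Lemma \ref{lem:lines}. This morphism is proper, and it is smooth because $H^1(\ell,T_j)=0$ for every $i$-line $\ell$. Its nonempty fibers are the spaces $\P^z$ of parallels. So it is a projective bundle structure on $\cU_i$. Its lines map isomorphically onto $j$-lines, and $K_\pi$ has degree zero on them.

\medskip\noindent\emph{Step 3: There is a projective bundle $Y'\to Y$ such that $Y'$ is a system with smaller $\sigma$.}

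\medskip
If (b) never occurs, take $Y'=\cU_i$. It carries the $n-1$ structures just described, the $\P^1$-bundle $\pi$, and the $\P^{r_i-1}$-bundle $Y'\to Y$. Their lines project to the classes $\ell_j$ ($j\neq i$), to $\ell_i$ and to $0$. So $Y'$ is a system of rank $n+1$, and $\sigma$ has decreased.

Assume that (b) occurs for some $j$. The summands of degree two form a line subbundle $L$ of the pullback of $\Omega_i$ to $\cU_j$. Over a fiber $F\simeq\P^{r}$ of $p_i$, where $r=r_i$, the variety $\cU_j$ is $F\times\P^{r_j-1}$. On each copy of $F$, the bundle $L$ is a subbundle $\cO(-d)\subset\Omega_F$, with $d\ge2$. Then
$$0=d\cdot c_r(\Omega_F(d))=(d-1)^{r+1}+(-1)^r,$$
so $d=2$ and $r=2t-1$ for some $t\ge2$.

By Remark \ref{rem:forms} we get a morphism from $\P^{r_j-1}$ to the variety of nondegenerate alternating forms up to scalars. This variety is affine, so the morphism is constant. Hence $L$ descends to a subbundle $L\subset\Omega_i$ on $Y$, and $K_i\equiv tL$.

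Take $Y'=\P(\Omega_i/L)$. It is the divisor of $\cU_i$, of class $K_\pi-L$, formed by the pointed isotropic lines. It is a $\P^{r-2}$-bundle over $Y$, and a $\P^1$-bundle over the relative isotropic Grassmannian. For each $k\neq i$ we have $L\cdot\ell_k=c_{ik}/t$, and we check the three cases.
\begin{itemize}
\item In case (a), let the type be $(d^r)$. Then $(2t-1)d/t=L\cdot\ell_k\le d$, so $d=0$ and $\Omega_i/L$ is trivial on $k$-lines.
\item In case (b) we have $L\cdot\ell_k=2$, so $\Omega_i/L$ has type $(1^{r-1})$.
\item Case (c) cannot occur. The effective divisor $Y'$ would have degree $-c_{ik}/t<0$ on the lines constructed in Step 2, and these cover $\cU_i$.
\end{itemize}
By Lemma \ref{lem:lift} all the $p_k$, $k\ne i$, lift to $Y'$. As before, $Y'$ is a system with smaller $\sigma$.

\medskip\noindent\emph{Step 4: Conclusion.}

\medskip
By induction $Y'\simeq G/P\times\Ott^s$, and $Y'\to Y$ is one of its elementary contractions. It either replaces $P$ by a larger reduced parabolic subgroup, or replaces a factor $\Ott$ by $Q^5$. In both cases $Y$ is standard. \qed

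\section{Applications}\label{sec:appl}

Let $(V,L)$ be a smooth polarized variety with a nontrivial action of $\Gm$, linearized on $L$. The action has \emph{bandwidth one} if the weights of $L$ at the fixed points are two consecutive integers. Let $Y$ be a system of rank two, with line bundles $L_-,L_+$ dual to its lines. The \emph{drum} over $Y$ is
$${\rm Proj}\textstyle\bigoplus_{m\geq0}H^0(Y,S^m(L_-\oplus L_+)).$$
Over $\C$, the relation between these notions was established in \cite[Section 4]{ORSW}. We recall the argument, to show that it does not depend on the field.

\begin{theorem}\label{thm:drum}
Let $(V,L)$ be a smooth polarized variety of Picard number one over $\Bbbk$, with a $\Gm$-action of bandwidth one. Then $V$ is a projective space, or the drum over one of the varieties of Remark \ref{rem:list}. If $T_V$ is nef, then $V$ is a projective space, an even-dimensional quadric, a Grassmannian or a spinor variety.
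\end{theorem}

\begin{proof}
The orbit map of a nonfixed point extends to $\P^1\to V$. The degree of $L$ on it is the difference of the weights at its ends, so it is one. Hence the stabilizer is the trivial group scheme, and the orbit joins fixed points of different weights.

By the Bia{\l}ynicki-Birula theorem \cite{BB}, there are then exactly two fixed components $X_\pm$. The weights on their normal bundles $N_\pm$ have absolute value one, and $V\setminus X_\mp$ is the total space of $N_\pm$. So $V^\circ=V\setminus(X_-\cup X_+)$ is a $\Gm$-torsor over
$$Y=\P(N_-^\vee)=\P(N_+^\vee).$$

If one fixed component is a divisor, it is ample, and the other is a point. Then $V$ is obtained by gluing an affine space and the total space of $\cO(1)$ over its projectivization, so it is a projective space.

Otherwise ${\rm Pic}(V)\simeq{\rm Pic}(X_\pm)$, and $Y$ has Picard number two. Let $L_\pm$ be the pullback to $Y$ of $L|_{X_\pm}$. Comparing the linearizations on $V^\circ$ shows that the tautological bundle of $\P(N_\pm^\vee)$ is $L_\mp-L_\pm$. So $Y$ is a system, and $L_-,L_+$ are dual to its lines. The weight decomposition of $H^0(V,mL)=H^0(V^\circ,mL)$ identifies $V$ with the drum over $Y$, and Theorem \ref{thm:main} gives the first assertion.

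If $T_V$ is nef, so are the $N_\pm$. As in \cite[Section 5]{ORS}, this forces all the entries of all the types to be at most one. For ${\rm B}_l(l-1,l)$, ${\rm C}_l(r,r+1)$, ${\rm F}_4(2,3)$ and ${\rm G}_2(1,2)$ we have $c\geq a$ or $c'\ge b$, so they are excluded. So are ${\rm B}_3(1,3)$ and $\Ott$, which contain lines of type $(0,2)$.

We are left with $\P^r\times\P^{r'}$, ${\rm A}_l(1,l)$, ${\rm A}_l(r,r+1)$ and ${\rm D}_l(l-1,l)$. They arise, by the above construction, from the standard actions of bandwidth one on $\P^{r+r'+1}$, $Q^{2l}$, ${\rm A}_{l+1}(r+1)$ and ${\rm D}_{l+1}(l+1)$. These are therefore their drums.
\end{proof}

\end{document}
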